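\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Exc}{\mathcal{E}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Isoperimetric Minimizers on High-Dimensional Cubes\\ and the Schwarz P Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tubular neighborhoods of faces do not solve the isoperimetric problem on the cube $[0,1]^n$ for all volumes when $n\geq 10$. We determine what replaces them, as $n\to\infty$, at every volume $v$ below a universal constant. Up to reflections, every minimizer differs by volume $O(n^{-1/2})$ from the set $\{\sqrt{2/n}\sum_i\cos(\pi x_i)>t\}$, a high-dimensional analogue of the region bounded by the Schwarz P surface; here $t$ is the upper Gaussian quantile of $v$. The minimal perimeter is
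\[
\pi\,\I_\gamma(v)\Big(1+\frac{t^2-3}{24\,n}+O(n^{-2})\Big),
\]
where $\I_\gamma$ is the Gaussian isoperimetric profile.

We also show that $t=\sqrt3$ is the exact threshold for dimension-free local minimality of this phase. Finally, in every dimension, minimizers of volume below a universal constant depend on all of the coordinates.
\end{abstract}

\section{Introduction}

Let $\Q^n=[0,1]^n$, and let $\I_n(v)$ denote the least relative perimeter of a subset of $\Q^n$ of volume $v$. A set attaining this value is called a minimizer. The profile $\I_n$ is non-increasing in $n$, and we denote its limit by $\I_\infty$. We write $\varphi$ and $\Phi$ for the standard Gaussian density and distribution function. Given $v\in(0,1/2]$, we define $t=t(v)\geq0$ and the Gaussian profile $\I_\gamma$ by
\[
\Phi(-t)=v,\qquad \I_\gamma(v)=\varphi(t).
\]

The classical candidates for minimizers are the tubular neighborhoods of the faces of $\Q^n$ and their complements \cite{Ros}. For $n=3$, Milman \cite{Milman} confirmed this prediction in an explicit range of volumes, and complete proofs were recently given by OpenAI \cite{OpenAI} and by Deng--Li--Liu \cite{DLL}. In any dimension, balls about a vertex minimize below a volume depending on $n$ \cite{MorganJohnson}. Coordinate half-spaces minimize at $v=1/2$ \cite{Hadwiger,BartheMaurey} and nearby \cite{AFM,Glaudo}, on an interval which Yu \cite{Yu} showed may be taken independent of $n$.

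On the other hand, adapting an argument of Pedrosa--Ritor\'e \cite{PedrosaRitore}, Milman \cite[Theorem 1.6]{Milman} proved that the prediction is false for all $n\geq10$. That argument is by contradiction and does not describe the actual minimizers. The purpose of this work is to describe them.

\subsection{Minimizers in high dimension}

It is known that
\begin{equation}\label{eq:known}
\sqrt{2\pi}\,\I_\gamma\leq\I_\infty\leq\pi\,\I_\gamma .
\end{equation}
The lower bound comes from Gaussian contraction \cite{BartheMaurey}. The upper bound is due to Yu, who tested level sets of sums of cosines. He also showed that it is asymptotically sharp as $v\to0$, and conjectured that it is an equality for $v\leq0.01589$ (see \cite[Section 1]{Yu} and the references therein).

The limiting value of the profile does not determine the shape of a minimizer. Indeed, by the central limit theorem, all of the sets $\{\sum_ia_i\sqrt2\cos(\pi x_i)>t\}$ with $\sum_i a_i^2=1$ and $\max_i|a_i|\to0$ have perimeter tending to $\pi\I_\gamma(v)$. We show that the isoperimetric problem selects one of them, namely
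\[
\PP_n(v):=\Big\{x\in\Q^n\;;\;\sqrt{\frac2n}\sum_{i=1}^n\cos(\pi x_i)>t\Big\}.
\]
For $n=3$ and $v=1/2$, its boundary is the familiar nodal approximation of the Schwarz P minimal surface. That surface is stable \cite{Ross}, but not minimizing.

\begin{theorem}\label{thm:main}
There is a universal constant $v_0>0$ so that for every $v\in(0,v_0]$ there is $C_v<\infty$ with the following properties for all $n$:
\begin{enumerate}
\item Every minimizer $E\subset\Q^n$ of volume $v$ satisfies, after reflecting $x_i\mapsto1-x_i$ in some of the coordinates,
\begin{equation}\label{eq:shape}
|E\,\Delta\,\PP_n(v)|\leq\frac{C_v}{\sqrt n}.
\end{equation}
\item The profile satisfies
\begin{equation}\label{eq:expansion}
\Big|\I_n(v)-\pi\,\I_\gamma(v)\Big(1+\frac{t^2-3}{24\,n}\Big)\Big|\leq\frac{C_v}{n^2}.
\end{equation}
\end{enumerate}
\end{theorem}

At a fixed volume, a tube about a face depends on a bounded number of coordinates. The true minimizers give asymptotically equal weight to all $n$ of them. Part of this phenomenon is already present in each finite dimension:

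\begin{theorem}\label{thm:all-n}
For all $n\geq2$ and $v\in(0,v_0]$, every minimizer of volume $v$ in $\Q^n$ depends on all $n$ coordinates. In particular, $\I_n(v)<\I_{n-1}(v)$.
\end{theorem}

\subsection{The threshold for local minimality}

The second term in \eqref{eq:expansion} changes sign at $v=\Phi(-\sqrt3)\simeq0.0416$, and this marks a transition. Denote
\[
\I_n^\delta(v):=\inf\{\mathrm{Per}(E;\Q^n)\;;\;|E|=v,\ |E\,\Delta\,\PP_n(v)|\leq\delta\}.
\]

\begin{theorem}\label{thm:local}
\begin{enumerate}
\item If $0<v<\Phi(-\sqrt3)$, there is $\delta=\delta(v)>0$ so that for all large $n$, \eqref{eq:expansion} holds with $\I^\delta_n$ in place of $\I_n$. The infimum is attained by a set satisfying \eqref{eq:shape}, which is therefore an $L^1$-local minimizer of perimeter at fixed volume.
\item If $\Phi(-\sqrt3)<v\leq1/2$, then $\limsup_{n\to\infty}\I_n^\delta(v)<\pi\I_\gamma(v)$ for every $\delta>0$.
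\end{enumerate}
\end{theorem}

Let us state what is not proved here. The value of $v_0$ given by our argument is effective but extremely small, far below the threshold conjectured in \cite{Yu}. We do not claim exact uniqueness or exact permutation symmetry for finite $n$. Our results also do not decide whether tubes are minimizing at all volumes when $4\leq n\leq9$.

\subsection{The main idea}

Rescale the cube to have side $\pi$, and let $\II$ be the second fundamental form of the boundary of a minimizer. We bound the average of $|\II|^2$ from both sides. When the mean-curvature is large, a nonlinear Hardy inequality shows that it is at least $1$. This is a counterpart for hypersurfaces of the integration by parts in the \'Emery--Yukich proof \cite{EmeryYukich} of the log-Sobolev inequality on the circle. Stability, tested on coordinate functions in the spirit of Hersch \cite{Hersch}, shows that it is at most $1+o(1)$.

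The remainder in the Hardy inequality must therefore be small. Together with the Heintze--Karcher inequality, this forces the signed distance to the boundary to be asymptotically Gaussian with variance $1$. The distance function then almost saturates the Poincar\'e inequality, and so is close to a sum of cosines.

The weights in this sum are determined at order $1/n$. To each vector of weights $a$ we attach a corrected model set, whose normalized perimeter is $1+\frac{t^2-3}{24}\sum a_i^4+O(\sum a_i^6)$. A dimension-free stability estimate shows that no nearby set does better than its model, up to the same error. When $t^2>3$, equal weights win.

\medskip

The curvature estimates and Theorem \ref{thm:all-n} are proved in Section \ref{sec:curv}. The model sets are studied in Section \ref{sec:model}. Section \ref{sec:rigid} shows that minimizers approach them, and Section \ref{sec:stab} contains the stability estimate. Theorems \ref{thm:main} and \ref{thm:local} are deduced in Section \ref{sec:proofs}.

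\section{Curvature estimates}\label{sec:curv}

\subsection{Preliminaries}

From here on we work on $\T^n=(\R/2\pi\mathbb Z)^n$, with its uniform probability measure $\mu$ and with $\sigma=(2\pi)^{-n}\mathcal H^{n-1}$. We write $A(E)=\sigma(\partial^*E)$, and identify $E\subset\Q^n$ with $\{x\in[-\pi,\pi]^n\,;\,(|x_i|/\pi)_i\in E\}$. The latter set is invariant under every reflection $x_i\mapsto-x_i$, and we call such sets \emph{even}. An even set is \emph{monotone} if decreasing any $|x_i|$ keeps a point inside it.

This identification preserves volume and divides perimeter by $\pi$. It takes minimizers in $\Q^n$ to minimizers in $\T^n$, whose profile is the concave function $\I_n/\pi$ \cite[Proposition 2.3 and Remark 2.4]{Milman}. In particular, by \eqref{eq:known},
\begin{equation}\label{eq:gauss}
A(E)\geq\sqrt{2/\pi}\;\I_\gamma(\mu(E))\qquad\text{whenever }\mu(E)\leq 1/2.
\end{equation}
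Set $c_i=\sqrt2\cos x_i$ and $g_a=\sum_ia_ic_i$. On even functions, $-\Delta$ has eigenvalue $0$ on the constants, eigenvalue $1$ on the span of the orthonormal system $\{c_i\}$, and all other eigenvalues are at least $2$.

Let $E$ be an even minimizer of volume $v$, $n\geq2$. We recall some standard facts. The reduced boundary $\Sigma$ is an analytic embedded hypersurface, and $\overline\Sigma\setminus\Sigma$ has dimension at most $n-8$ \cite{Morgan}. Let $\n$ be its outer normal and $\II=\nabla_\Sigma\n$, which we regard as a symmetric $n\times n$ matrix annihilating $\n$. The mean-curvature $\lambda=\mathrm{tr}\,\II$ is constant, and is a supergradient of $\I_n/\pi$ at $v$. On $\Sigma$,
\[
|\nabla_\Sigma x_i|^2=1-\n_i^2,\quad\Delta_\Sigma x_i=-\lambda\n_i,\quad\nabla_\Sigma\n_i\cdot\nabla_\Sigma x_i=\II_{ii},\quad\Delta_\Sigma\n_i=-|\II|^2\n_i,
\]
and $\sum_i|\nabla_\Sigma\n_i|^2=|\II|^2$.

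There are compactly supported cutoffs on $\Sigma$, with values in $[0,1]$, which tend to $1$ and whose Dirichlet energies tend to $0$ \cite{SternbergZumbrun,MorganRitore}. Consequently, the divergence theorem holds for bounded locally Lipschitz tangent fields with integrable divergence. Moreover, $|\II|\in L^2(\Sigma)$, and the stability inequality
\begin{equation}\label{eq:stable}
\int_\Sigma|\II|^2(f-\bar f)^2\,d\sigma\leq\int_\Sigma|\nabla_\Sigma f|^2\,d\sigma
\end{equation}
holds for bounded locally Lipschitz $f$, where $\bar f$ is the average of $f$ over $\Sigma$.

\begin{lemma}\label{lem:lambda}
There is $v_0\in(0,\Phi(-\sqrt3))$ so that $70\leq\lambda\leq\frac1{\pi v}$ for all $n\geq2$ and $v\leq v_0$.
\end{lemma}
\begin{proof}
We have $\I_n(w)/\pi\leq A(E)+\lambda(w-v)$ for all $w$. Taking $w=0$ and using $A(E)\leq1/\pi$ gives the upper bound. Next fix $w\in(0,1/10)$ with $\sqrt{2/\pi}\,\I_\gamma(w)\geq71w$, and set $v_0=w^2$. If $\lambda<70$ then $A(E)\geq w$ by \eqref{eq:gauss}. This is impossible, since comparison with a cylinder gives $A(E)\leq\sqrt{v/\pi}<w$.
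\end{proof}

We assume $v\leq v_0$ for the rest of this section. The next argument is due to Ritor\'e (see \cite{Ros}).

\begin{lemma}\label{lem:monotone}
After translating some of the coordinates by $\pi$, $E$ is monotone.
\end{lemma}
\begin{proof}
$\Sigma$ is connected, since otherwise \eqref{eq:stable} applied to the indicator of a component would give $\II\equiv0$. By symmetry, $\n_i=0$ where $x_i\in\{0,\pi\}$. Suppose that $\n_i$ takes both signs on $\{0<x_i<\pi\}$. A non-trivial combination $f$ of its positive and negative parts there, extended by zero, has $\bar f=0$. By the equation for $\n_i$, it gives equality in \eqref{eq:stable}, so $\Delta_\Sigma f+|\II|^2f$ is constant. Thus $f$ is analytic. It vanishes on $\Sigma\cap\{-\pi<x_i<0\}$, hence everywhere, a contradiction. We may therefore assume that $\n_i\sin x_i\geq0$ for all $i$, which is the claim.
\end{proof}

\subsection{A nonlinear Hardy inequality}

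Define $e\geq0$ on $\Sigma$ by
\[
e^2:=\sum_i\n_i^4+\sum_i(\II_{ii}\sin x_i-\n_i\cos x_i)^2 .
\]

\begin{proposition}\label{prop:hardy}
With a universal constant $C$,
\[
\int_\Sigma\sum_i\n_i^4\,d\sigma\leq\int_\Sigma(|\II|^2-1)\,d\sigma,\qquad\int_\Sigma e^2d\sigma\leq C\lambda^2\int_\Sigma(|\II|^2-1)\,d\sigma .
\]
\end{proposition}
\begin{proof}
Fix $i$ and write $x=x_i$, $u=\n_i$ and $r=1-u^2$. For $k\in(0,1)$, let $z$ be the odd periodic function equal to $k\tan(k(\frac\pi2-x))$ on $(0,\pi)$, so that $z'=-k^2-z^2$. Set
\[
w(u)=ur^5,\qquad\Lambda(u)=\int_0^1y^2(1-y^2u^2)^5dy,\qquad F(x,u)=\tfrac12zw^2+\tfrac12\lambda u^3\Lambda .
\]
With $p=w'=r^4(1-11u^2)$ we have $F_u=w(zp+\lambda u/2)$. The function $F$ is bounded and locally Lipschitz on $\Sigma$, because $u=0$ where $z$ jumps. Integrating $\dv_\Sigma(F\nabla_\Sigma x)=rF_x+F_u\II_{ii}-\lambda uF$, we obtain
\begin{equation}\label{eq:square}
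\int_\Sigma|\nabla_\Sigma u|^2=\int_\Sigma|\nabla_\Sigma u-F_u\nabla_\Sigma x|^2+\int_\Sigma Q,
\end{equation}
where
\begin{align*}
Q&=2\lambda uF-2rF_x-rF_u^2\\
&=k^2rw^2+\lambda^2u^4\Lambda+w^2\Big[r(1-p^2)z^2+(1-rp)\lambda uz-\tfrac14r\lambda^2u^2\Big].
\end{align*}
We claim that $Q\geq k^2u^2+u^4$. By continuity we may assume that $s=u^2\in(0,1)$. First, $1+p\geq\frac53r^6$: since $r^{-4}\geq1+4s+10s^2+20s^3$,
\[
3r^{-4}\big(1+p-\tfrac53r^6\big)\geq(1-7s)^2+3s(1-8s+20s^2)>0 .
\]
Hence $-1<p\leq r<1$. Minimizing over $z$, the square bracket is at least
\[
-\frac{\lambda^2u^2}{4r}\Big(1+\frac{(r-p)^2}{1-p^2}\Big)\geq-\frac{\lambda^2u^2}{2r(1+p)}\geq-\frac{3\lambda^2u^2}{10\,r^7}.
\]
By Bernoulli's and Jensen's inequalities, $\Lambda\geq\int_0^1y^2r^{5y^2}dy\geq r^3/3$. Also $\Lambda\geq\Lambda(1)=\frac{256}{9009}$. As $\lambda\geq70$,
\[
Q\geq k^2u^2r^{11}+\tfrac1{10}\lambda^2u^4\Lambda\geq k^2u^2-11u^4+13u^4,
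\]
proving the claim.

The first integrand on the right of \eqref{eq:square} is at least $(\II_{ii}-rF_u)^2$. Let $k\to1$, so that $z\to\cot x$, and use Fatou's lemma. In the limit, $rF_u\sin x=u\cos x+O(\lambda u^2)$. Summing over $i$ gives both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all-n}]
If $E$ does not depend on $x_i$, then $\cos x_i$ and $\sin x_i$ have mean zero on $\Sigma$. Adding the two inequalities \eqref{eq:stable} gives $\int_\Sigma(|\II|^2-1)\leq0$, contradicting Proposition \ref{prop:hardy}. If $\I_n(v)=\I_{n-1}(v)$, the product of a minimizer in $\Q^{n-1}$ with $[0,1]$ would be such a set.
\end{proof}

\subsection{The reverse inequality}

In the sequel, $C$, $c$ and the constants implicit in $O(\cdot)$ depend only on $v$.

\begin{proposition}\label{prop:upper}
$\int_\Sigma(|\II|^2-1)\,d\sigma\leq C/\sqrt n$. Consequently, $\int_\Sigma e^2d\sigma\leq C/\sqrt n$.
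\end{proposition}
\begin{proof}
For smooth $f$ on $\T^n$, the divergence theorem on $\Sigma$ gives
\[
\int_\Sigma\Delta f=\int_\Sigma\big(\nabla^2f(\n,\n)+\lambda\nabla f\cdot\n\big).
\]
Apply this to $g_a$ for all unit vectors $a$, and to $q_0=\frac1n\sum_i\cos2x_i$. We find that $\sum_i\bar c_i^{\,2}\leq C$ and $|\bar q_0|\leq C/\sqrt n$. Hence
\[
\frac1n\sum_i(c_i-\bar c_i)^2\geq1+(q_0-\bar q_0)-\frac C{\sqrt n},\qquad\frac1n\sum_i|\nabla c_i|^2=1-q_0 .
\]
Let $M=\int_\Sigma|\II|^2$. By Cauchy--Schwarz and \eqref{eq:stable}, $\int_\Sigma|\II|^2|q_0-\bar q_0|\leq C\sqrt{M/n}$. Averaging \eqref{eq:stable} over $f=c_i$ now yields
\[
M\big(1-C/\sqrt n\big)-C\sqrt{M/n}\leq A(E)+C/\sqrt n .
\]
This proves the claim for large $n$, which is the only case we use; in the finitely many remaining dimensions the constant is allowed to depend on $E$.
\end{proof}

\section{Model sets}\label{sec:model}

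In this section $v\in(0,1/2]$ is arbitrary. For a unit vector $a\in\R^n$, denote
\[
\alpha=\max_i|a_i|,\qquad\kappa=\sum_ia_i^4,\qquad\omega=\sum_ia_i^6,
\]
so that $\max(\alpha^6,\kappa^2)\leq\omega\leq\alpha^2\kappa$. We assume that $\alpha\leq\alpha_0$ for a small $\alpha_0=\alpha_0(v)$. Define
\[
q=\sum_ia_i^2\cos2x_i,\qquad\beta=-\frac t6,\qquad G=G_a=g_a+\beta q .
\]
The \emph{model set} is $F_a=\{G>\tau\}$, with $\tau$ chosen so that $\mu(F_a)=v$. We write $S=\{G=\tau\}$ and
\[
Z=|\nabla G|^2-1,\qquad W=\nabla^2G(\nabla G,\nabla G).
\]
Directly from the definitions,
\begin{equation}\label{eq:pointwise}
|Z+q|+|W|+|\nabla q|+|\nabla Z|+|\nabla W|+\|\nabla^2G\|_{op}\leq C\alpha .
\end{equation}

Let $[f](s)=\int_{\{G=s\}}f\,|\nabla G|^{-1}d\sigma$ be the density of the push-forward of $f\mu$ by $G$. The critical set of $G$ is non-degenerate in the normal directions and has codimension at least $\alpha^{-2}\geq3$, so $[f]$ is continuous when $f$ is. The following is an Edgeworth expansion. We write $\He_k$ for the monic Hermite polynomials.

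\begin{lemma}\label{lem:edge}
Uniformly in $s$, and up to errors $O(\omega)$,
\begin{align*}
\mu(G>s)&=\Phi(-s)+\kappa\varphi\big(\tfrac{\beta^2}4\He_1+\tfrac\beta4\He_2-\tfrac1{16}\He_3\big),\\
[1]&=\varphi+\kappa\varphi\big(\tfrac{\beta^2}4\He_2+\tfrac\beta4\He_3-\tfrac1{16}\He_4\big),\\
[Z]&=\kappa\varphi\big(2\beta^2+\tfrac{3\beta}2\He_1-\tfrac14\He_2\big),\qquad[Z^2]=\tfrac12\kappa\varphi .
\end{align*}
Each of $[Z^3]$, $[Z^4]$, $[(Z+q)^2]$, $[W^2]$ and $\int Z^4d\mu$ is $O(\omega)$. Finally,
\begin{equation}\label{eq:bary}
\int_{\{G>s\}}c_i\,d\mu=a_i[1](s)+O(|a_i|^3).
\end{equation}
\end{lemma}
\begin{proof}
Write $G=\sum_i\xi_i(x_i)$ and $\chi_i(\theta)=\int e^{\mathbf i\theta\xi_i}d\mu$. The phase $\xi_i/a_i$ is $C^3$-close to $\sqrt2\cos x_i$. Therefore
\[
|\chi_i(\theta)|\leq(1+ca_i^2\theta^2)^{-1/4},
\]
by Taylor's formula when $|a_i\theta|$ is small, van der Corput's lemma when it is large, and compactness in between. By concavity of the logarithm, the product of all but at most four of the $|\chi_i|$ is at most
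\begin{equation}\label{eq:envelope}
(1+c\alpha_0^2\theta^2)^{-1/(8\alpha_0^2)}\leq C(1+|\theta|)^{-10}.
\end{equation}
Each of $Z$, $Z+q$ and $W$ has the form $\sum_if_i(x_i)$ with $|f_i|\leq Ca_i^2$. Expanding the powers, we see that the Fourier transforms of all the densities in question are $O((1+|\theta|)^{-10})$. In the inversion formula, the frequencies $|\theta|>c/\alpha$ thus contribute $O(\alpha^9)=O(\omega)$.

For $|\theta|\leq c/\alpha$ we have $|\log\chi_i+a_i^2\theta^2/2|\leq a_i^2\theta^2/4$, and we set $\langle f_i\rangle=\chi_i^{-1}\int f_ie^{\mathbf i\theta\xi_i}d\mu$. The terms of $Z$ are
\[
\zeta_i=-a_i^2\cos2x_i+4\sqrt2\beta a_i^3\sin x_i\sin2x_i+4\beta^2a_i^4\sin^22x_i .
\]
The substitution $x_i\mapsto\pi-x_i$ shows that $\chi_i$ and the $\langle f_i^k\rangle$ are even in $a_i$. Taylor expansion in $a_i$ gives, with errors bounded by $a_i^6$ times a polynomial in $|\theta|$,
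\begin{align*}
\log\chi_i&=-\tfrac12a_i^2\theta^2+a_i^4\big(\tfrac{\beta^2}4(\mathbf i\theta)^2+\tfrac\beta4(\mathbf i\theta)^3-\tfrac1{16}(\mathbf i\theta)^4\big),\\
\langle\zeta_i\rangle&=a_i^4\big(2\beta^2+\tfrac{3\beta}2\mathbf i\theta-\tfrac14(\mathbf i\theta)^2\big),\qquad\langle\zeta_i^2\rangle=\tfrac12a_i^4,\qquad\langle\zeta_i^3\rangle=\langle\zeta_i^4\rangle=0 .
\end{align*}
The terms of $Z+q$ and $W$ are $O(|a_i|^3)$, so their first and second moments are of order $a_i^4$ and $a_i^6$. Multiply out using independence and $\kappa^2\leq\omega$. Then invert, noting that $(\mathbf i\theta)^ke^{-\theta^2/2}$ is the transform of $\He_k\varphi$. This gives the statements on densities, and $\theta=0$ gives the bound on $\int Z^4d\mu$. The error in $\log\chi_i$ carries a factor $\theta$, so we may divide by $\theta$ and obtain $\mu(G>s)$ in the same way.

Lastly, $\int c_ie^{\mathbf i\theta\xi_i}d\mu-\mathbf i\theta a_i\chi_i$ is odd in $a_i$ and has no linear term. It is thus $O(|a_i|^3|\theta|(1+\theta^2))$ for all $\theta$, and \eqref{eq:bary} follows from \eqref{eq:envelope}.
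\end{proof}

Let $\nu=-\nabla G/|\nabla G|$. Since $-\Delta G=G+3\beta q$, the mean-curvature of the level sets of $G$ is
\begin{equation}\label{eq:H}
H:=\dv\nu=\frac{G-tq/2}{(1+Z)^{1/2}}+\frac W{(1+Z)^{3/2}} .
\end{equation}

\begin{proposition}\label{prop:model}
We have $\tau=t+O(\kappa)$, and
\[
A(F_a)=\varphi(t)\Big(1+\frac{t^2-3}{24}\,\kappa\Big)+O(\omega),\qquad\int_{S\cap\{|Z|\leq1/2\}}(H-t)^2d\sigma=O(\omega).
\]
\end{proposition}
\begin{proof}
The estimate for $\tau$ follows from Lemma \ref{lem:edge}. It implies that $\varphi(\tau)-t\Phi(-\tau)=\varphi(t)-tv+O(\kappa^2)$. Next,
\[
A(F_a)=[\sqrt{1+Z}](\tau)=\big([1]+\tfrac12[Z]-\tfrac18[Z^2]\big)(\tau)+O(\omega).
\]
Subtract $tv=t\mu(G>\tau)$ and use $\He_{k+1}(t)-t\He_k(t)=-k\He_{k-1}(t)$. The coefficient of $\kappa\varphi(t)$ in $A(F_a)-\varphi(t)$ is found to be
\[
\Big(-\frac{\beta^2}4-\frac{\beta t}2+\frac{3(t^2-1)}{16}\Big)+\Big(\beta^2+\frac{3\beta t}4-\frac{t^2-1}8\Big)-\frac1{16}=\frac{3\beta^2+\beta t}4+\frac{t^2-2}{16}.
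\]
For $\beta=-t/6$ this equals $(t^2-3)/24$. Finally, by \eqref{eq:H}, $|H-t|\leq C(\kappa+|Z+q|+Z^2+|W|)$ on $S\cap\{|Z|\leq1/2\}$, and Lemma \ref{lem:edge} applies.
\end{proof}

\section{Asymptotic rigidity}\label{sec:rigid}

Fix $v\leq v_0$, and for each $n$ let $E=E_n\subset\T^n$ be an even minimizer of volume $v$. All limits in this section are as $n\to\infty$. By Proposition \ref{prop:upper}, $e\to0$ in $L^2(\Sigma)$ and $|\II|$ stays bounded in $L^2(\Sigma)$. We begin with a law of large numbers.

\begin{lemma}\label{lem:lln}
If $h$ is smooth, even and $2\pi$-periodic, then
\[
\sum_ih(x_i)\n_i^2\to\frac1\pi\int_{-\pi}^\pi h(x)\sin^2x\,dx\quad\text{in }L^2(\Sigma).
\]
\end{lemma}
\begin{proof}
Subtracting a constant, assume that the right-hand side is zero, and denote the left-hand side by $f$. The function $\zeta(x)=\sin^{-2}x\int_0^xh(y)\sin^2y\,dy$ is smooth and periodic, vanishes at $0$ and $\pi$, and satisfies $\zeta'+2\zeta\cot x=h$. For $Y=\sum_i\zeta(x_i)\n_i^2\nabla_\Sigma x_i$ we have $|Y|\leq C_he$ and
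\[
\dv_\Sigma Y=\sum_i\big(\zeta'(x_i)\n_i^2(1-\n_i^2)+2\zeta(x_i)\n_i\II_{ii}-\lambda\zeta(x_i)\n_i^3\big)=f+O_h(e).
\]
Since $|f|\leq C_h$ and $|\nabla_\Sigma f|\leq C_h(1+|\II|)$, integration by parts gives $\int_\Sigma f^2\leq C_h\int_\Sigma e(1+|\II|)\to0$.
\end{proof}

For $s\in\R$, let $J_s=\det(\Id+s\II)$ where $\Id+s\II>0$, and $J_s=0$ elsewhere on $\Sigma$. Note that $J_s\leq\exp(\lambda s)$.

\begin{lemma}\label{lem:jac}
For each fixed $s$, $\int_\Sigma J_s\,d\sigma\leq A(E)\exp(\lambda s-s^2/2)+o(1)$.
\end{lemma}
\begin{proof}
By Hadamard's inequality, $\log J_s\leq\sum_i\log(1+s\II_{ii})$ where $J_s>0$. For $z>-1$ and $y<1$,
\[
\log(1+z)\leq z-zy-y-\log(1-y).
\]
Apply this with $z=s\II_{ii}$ and $y=s\,h(x_i)\n_i\sin x_i$, where $h$ is as in Lemma \ref{lem:lln}. Outside a subset of $\Sigma$ of measure $o(1)$, we have $e=o(1)$ and so $\max_i|\n_i|=o(1)$. By Lemma \ref{lem:lln}, outside such a subset,
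\begin{align*}
\log J_s&\leq\lambda s-s^2\sum_i\big(h(x_i)\cos x_i-\tfrac12h(x_i)^2\sin^2x_i\big)\n_i^2+o(1)\\
&=\lambda s-\frac{s^2}2+\frac{s^2}{2\pi}\int_{-\pi}^\pi(\cos x-h(x)\sin^2x)^2dx+o(1).
\end{align*}
The last integral can be made arbitrarily small by the choice of $h$. On the exceptional subset we use $J_s\leq\exp(\lambda s)$.
\end{proof}

\begin{proposition}\label{prop:rigid}
There are unit vectors $a=a^{(n)}$ with $\max_i|a_i|\to0$ and $\mu(E\,\Delta\,\{g_a>t\})\to0$.
\end{proposition}
\begin{proof}
Let $d$ be the signed distance to $\overline\Sigma$, negative in $E$. Nearest points on $\overline\Sigma$ are regular, so the Heintze--Karcher inequality \cite{HeintzeKarcher,Gromov} applies: the law of $d$ under $\mu$ has density at most $\int_\Sigma J_s\,d\sigma$ at $s$. By the Poincar\'e inequality, $\mathrm{Var}(d)\leq1$. As $\mu(d<0)=v$, the second moments of $d$ are bounded.

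Pass to a subsequence along which the law of $d$ converges, $\lambda\to\lambda_*$ and $A(E)\to A_*$. By Lemma \ref{lem:jac}, the limit law has density at most $A_*\varphi(s-\lambda_*)/\varphi(\lambda_*)$. It gives masses $\Phi(-t)$ and $\Phi(t)$ to the two half-lines, and so
\[
A_*\geq\max\Big(\Phi(-t)\frac{\varphi(\lambda_*)}{\Phi(-\lambda_*)}\,,\ \Phi(t)\frac{\varphi(\lambda_*)}{\Phi(\lambda_*)}\Big).
\]
The first entry is strictly increasing in $\lambda_*$, the second is strictly decreasing, and both equal $\varphi(t)$ at $\lambda_*=t$. On the other hand, $A_*\leq\varphi(t)$ by minimality and Proposition \ref{prop:model}. Hence $\lambda_*=t$ and $A_*=\varphi(t)$. It follows that $d$ converges in law to a Gaussian with mean $t$ and variance $1$, along the entire sequence.

In particular $\int d\,d\mu\to t$ and $\mathrm{Var}(d)\to1=\int|\nabla d|^2d\mu$. Expanding the even function $d$ in eigenfunctions, we obtain unit vectors $a$ with $\|t-d-g_a\|_{H^1(\mu)}\to0$. Since the limit law has no atoms, $\mu(E\,\Delta\,\{g_a>t\})\to0$. Finally $|\nabla d|=1$ almost everywhere, while $|\nabla g_a|^2=1-q$ with $|q|\leq1$. Thus $\kappa=2\int q^2d\mu\to0$.
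\end{proof}

\section{Dimension-free stability}\label{sec:stab}

The next estimate is of the type introduced by Fuglede \cite{Fuglede} (see \cite{AFM} for tori). Here the constants must not depend on $n$, so we work directly with sets of finite perimeter and make no use of regularity theory. Denote $b(E)=(\int_Ec_i\,d\mu)_{i=1}^n$.

\begin{proposition}\label{prop:stab}
For every $v\in(0,1/2]$ there are $\delta,c,C>0$ with the following property. Let $E\subset\T^n$ be monotone of volume $v$, and assume that $\mu(E\,\Delta\,\{g_{a'}>t\})\leq\delta$ for some unit vector $a'$ with $\max_i|a_i'|\leq\delta$. Then, for $a=b(E)/|b(E)|$,
\[
A(E)\geq A(F_a)+c\,\mu(E\,\Delta\,F_a)^2-C\sum_ia_i^6 .
\]
Moreover, $a_i\geq0$, and $\max_ia_i\to0$ as $\delta\to0$, uniformly in $n$.
\end{proposition}

We will need a Poincar\'e inequality for functions of bounded variation.

\begin{lemma}\label{lem:poincare}
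Let $u\in BV(\T^n)$ be even and bounded, with distributional gradient $p\,\mu+m$, where $p\in L^2(\mu)$ and $m$ is a measure of total variation $\|m\|$. Let $u_0$ be the projection of $u$ on the span of $1,c_1,\ldots,c_n$. Then
\[
\|u\|_2^2\leq\tfrac12\|p\|_2^2+3\|u_0\|_2^2+3\|u\|_\infty\|m\| .
\]
\end{lemma}
\begin{proof}
Let $f=(1-\Delta)^{-1}u=\int_0^\infty e^{-s}e^{s\Delta}u\,ds$. The heat kernel bound $\|\nabla e^{s\Delta}u\|_\infty\leq\|u\|_\infty/\sqrt{\pi s}$ shows that $f\in C^1$ and $\|\nabla f\|_\infty\leq\|u\|_\infty$. Set $M=-\int u\Delta f\,d\mu$. Expanding in eigenfunctions,
\[
M\geq\tfrac23\|u-u_0\|_2^2,\qquad\|\nabla f\|_2^2\leq\tfrac13M+\tfrac14\|u_0\|_2^2 .
\]
Integrating by parts, $M\leq\frac32\|\nabla f\|_2^2+\frac16\|p\|_2^2+\|u\|_\infty\|m\|$. Combining the three inequalities proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
We choose in turn $\eta$ small, $R$ large, $\eps\leq\eta^2$ small, and finally $\delta$. As before, $C$ and $O(\cdot)$ depend only on $v$, whereas $C'$ may also depend on $\eta,R,\eps$. We write $o(1)$ for quantities tending to $0$ with $\delta$, uniformly in $n$.

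\medskip\noindent\textbf{Step 1. Coordinates.}
The functions $G_a$ have uniformly bounded densities by Lemma \ref{lem:edge}. Hence $\mu(F_a\,\Delta\,\{g_{a'}>t\})=o(1)$ for any unit vector $a$ with $|a-a'|=o(1)$. By Bessel's inequality and \eqref{eq:bary}, $|b(E)-\varphi(t)a'|=o(1)$. So for $a=b(E)/|b(E)|$ and $F=F_a$ we have
\[
\alpha=o(1),\qquad\mu(E\,\Delta\,F)=o(1).
\]
Monotonicity of $E$ gives $a_i\geq0$. By Lemma \ref{lem:edge} and Markov's inequality, the set $B=\{|Z|>\eps\}$ satisfies
\begin{equation}\label{eq:bad}
\mu(B)+\sigma(S\cap B)\leq C'\omega .
\end{equation}

Let $X=\nabla G/|\nabla G|^2$. On $\{|Z|\leq1/2\}$, \eqref{eq:pointwise} and \eqref{eq:H} give $\|\nabla X\|_{op}\leq C\alpha$ and
\[
|\dv X+G|+|X\cdot\nabla H-1|\leq C(1+|G|)(|Z|+\alpha).
\]
Let $S'=S\cap\{|Z|<4\eps\}$. Flowing $y\in S'$ along $X$ for time $|s|<R$ gives coordinates $(y,s)$ on an open set $U$, in which $G=\tau+s$. Along each orbit $Z$ changes by $o(1)$. Thus $|Z|<5\eps$ on $U$, and the orbits starting from $S''=S\cap\{|Z|\leq2\eps\}$ cover $\{|G-\tau|<R\}\setminus B$.

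In these coordinates $\partial_s$ is orthogonal to the level sets, and the metric is within a factor $1+O(\eta)$ of the product metric of $S'\times(-R,R)$. Moreover,
\begin{equation}\label{eq:coords}
d\mu=(1+O(\eta))\frac{\varphi(t+s)}{\varphi(t)}\,d\sigma(y)\,ds,\qquad H(y,s)=H(y,0)+(1+O(\eta))s .
\end{equation}
Since $a_i\geq0$ is small, $\sin x_i\,\partial_iG\leq0$, so no $|x_i|$ increases along the flow. By monotonicity, $E\cap U=\{s>-\tilde k(y)\}$ up to a null-set, for a function $\tilde k$ of locally bounded variation with values in $[-R,R]$.

Let $k_0$ be the truncation of $\tilde k$ to $[-\eps,\eps]$. Let $k$ be $k_0$ multiplied by a smooth cutoff in $Z(y)$, equal to $1$ on $S''$ and to $0$ where $|Z|\geq3\eps$. Let $Y=\chi_1(G-\tau)\chi_2(Z)\nu$, where the smooth cutoffs $\chi_1,\chi_2$ equal $1$ on $[-\eps,\eps]$ and $[-5\eps,5\eps]$, and vanish outside $[-2\eps,2\eps]$ and $[-6\eps,6\eps]$, respectively. Thus $|Y|\leq1$ and $|\dv Y|\leq C'$. Denote $D=1_E-1_F$ and
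\[
\Exc=\int_{\partial^*E}(1-Y\cdot\n)\,d\sigma,\qquad K=\int_{S'}k^2d\sigma,\qquad T=\int_{\{|G-\tau|>\eps\}}|D|\,d\mu .
\]

\medskip\noindent\textbf{Step 2. Calibration.}
By the divergence theorem, \eqref{eq:bad} and $\int D\,d\mu=0$,
\[
A(E)-A(F)\geq\Exc+\int D\,(\dv Y-t)\,d\mu-C'\omega .
\]
On $S''\times[-\eps,\eps]$ we have $\dv Y=H$, and integrating against $D$ amounts to integrating in $s$ from $-k(y)$ to $0$. The rest of $E\,\Delta\,F$ has measure at most $T+C'\omega$. By \eqref{eq:coords}, Proposition \ref{prop:model} and Cauchy--Schwarz,
\begin{equation}\label{eq:energy}
A(E)-A(F)\geq\Exc-\big(\tfrac12+C\eta\big)K-C'(T+\omega).
\end{equation}

\medskip\noindent\textbf{Step 3. The tail.}
Let $\zeta$ be a smooth function of $G$ with values in $[0,1]$, equal to $0$ where $|G-\tau|\leq\eps/2$ and to $1$ where $|G-\tau|\geq\eps$. By Markov's inequality for $k$, the part of $E\,\Delta\,F$ where $|G-\tau|>\eps/2$ has measure at most $C'(T+K+\omega)$. As $\zeta$ vanishes on $S$,
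\[
\int_{\partial^*E}\zeta\,d\sigma\leq\Exc+\int D\,\dv(\zeta Y)\,d\mu\leq\Exc+C'(T+K+\omega).
\]
The total variation of $\zeta|D|$ obeys a bound of the same form. This function vanishes outside a set of measure $o(1)$, and $\I_\gamma(w)/w\to\infty$ as $w\to0$. By the co-area formula and \eqref{eq:gauss}, its integral is at most $o(1)$ times its total variation. Since that integral is at least $T$, we conclude that
\begin{equation}\label{eq:tail}
T\leq o(1)\,(\Exc+K+\omega).
\end{equation}

\medskip\noindent\textbf{Step 4. Extending $k$ to the torus.}
On $S'\times(-\eps,\eps)$ we have $Y=\nu$, so the area formula for subgraphs gives
\[
\Exc\geq(1-C\eta)\int_{S'}\big(\sqrt{1+|\nabla k_0|^2}-1\big)d\sigma ,
\]
where the integral includes the total variation of the singular part of the gradient. The integrand is at least $\frac{1-\eps}2|\nabla k_0|^2$ where $|\nabla k_0|\leq\sqrt\eps$, and at least $\frac{\sqrt\eps}3|\nabla k_0|$ elsewhere. Thus the gradient of $k_0$ is the sum of a field of squared $L^2$ norm at most $(2+C\eta)\Exc$ and a measure of mass at most $C\Exc/\sqrt\eps$.

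Let $\psi(s)=\min(1,R-|s|)$, and define $u=k(y)\psi(s)$ on $U$ and $u=0$ elsewhere. This is an even function with $|u|\leq\eps$. We chose $R$ so large that the Gaussian tails over $|s|\geq R-1$ contribute $O(\eta)$ below. By \eqref{eq:bad} and \eqref{eq:coords}, the gradient of $u$ has the form $p\,\mu+m$, and
\begin{equation}\label{eq:u}
\begin{gathered}
\varphi(t)\|u\|_2^2\geq(1-C\eta)K,\qquad\|u\|_\infty\|m\|\leq C\eta\,\Exc,\\
\varphi(t)\|p\|_2^2\leq(2+C\eta)\Exc+C\eta K+C'\omega .
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 5. The low modes.}
We claim that
\begin{equation}\label{eq:low}
\|u_0\|_2^2\leq C\eta K+C'(T+\omega).
\end{equation}
On $U$ we have $g_a=t+s+O(\eta)$. Since $\int_\R(t+s)\varphi(t+s)ds=0$, \eqref{eq:coords} gives $|\int ug_a\,d\mu|\leq C\eta\sqrt K$.

Now let $f=1$, or $f=g_\theta$ for a unit vector $\theta\perp a$. In the latter case,
\[
\nabla f\cdot\nabla G=-\sum_i\theta_ia_i\cos2x_i+O(\alpha)
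\]
has $L^2(\mu)$ norm $O(\alpha)$. In both cases, therefore, the oscillation of $f$ along the orbits has $L^2(S')$ norm $o(1)$. Averaging over $|s|\leq1$ then shows that $\|f\|_{L^2(S')}\leq C$. By \eqref{eq:bad}, \eqref{eq:coords} and Cauchy--Schwarz, both $\varphi(t)\int uf\,d\mu$ and $\int Df\,d\mu$ differ from $\int_{S'}kf\,d\sigma$ by at most
\[
C\eta\sqrt K+C'\sqrt{T+\omega}.
\]
But $\int D\,d\mu=0$, and $\int Dg_\theta\,d\mu=\theta\cdot(b(E)-b(F))=O(\sqrt\omega)$ by \eqref{eq:bary} and the choice of $a$. This proves \eqref{eq:low}.

\medskip\noindent\textbf{Step 6. Conclusion.}
Insert \eqref{eq:u} and \eqref{eq:low} into Lemma \ref{lem:poincare}, and absorb $C'T$ using \eqref{eq:tail}. We obtain $K\leq(1+C\eta)\Exc+C'\omega$. For $\eta$ small, \eqref{eq:energy} and \eqref{eq:tail} now give
\[
A(E)-A(F)\geq\tfrac14\Exc-C'\omega .
\]
Finally, $\mu(E\,\Delta\,F)\leq C\sqrt K+T+C'\omega$, so $\mu(E\,\Delta\,F)^2\leq C'(\Exc+\omega)$.
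\end{proof}

\section{Selection of the weights}\label{sec:proofs}

Let $a^*=(1,\ldots,1)/\sqrt n$, so that $\PP_n(v)=\{g_{a^*}>t\}$.

\begin{lemma}\label{lem:select}
Let $t>\sqrt3$ and let $n$ be large. Let $E$ be as in Proposition \ref{prop:stab}, with $\delta=\delta(v)$ small enough, and assume that $A(E)\leq A(F_{a^*})$. Then
\[
A(E)=\varphi(t)\Big(1+\frac{t^2-3}{24\,n}\Big)+O(n^{-2}),\qquad\mu(E\,\Delta\,\PP_n(v))=O(n^{-1/2}).
\]
\end{lemma}
\begin{proof}
Let $a=b(E)/|b(E)|$ and $\rho=\sum_i(a_i^2-\frac1n)^2=\kappa-\frac1n$. Separating the indices with $a_i^2\leq2/n$ from the others, we see that $\omega\leq4n^{-2}+4\alpha^2\rho$. By Propositions \ref{prop:model} and \ref{prop:stab},
\[
0\geq A(E)-A(F_{a^*})\geq\Big(\varphi(t)\frac{t^2-3}{24}-C\alpha^2\Big)\rho+c\,\mu(E\,\Delta\,F_a)^2-\frac C{n^2}.
\]
For small $\delta$ the coefficient of $\rho$ is bounded below by a positive constant. This gives the expansion of $A(E)$, together with $\mu(E\,\Delta\,F_a)\leq C/n$ and $\rho\leq C/n^2$. As $a_i\geq0$, we get $|a-a^*|^2\leq n\rho\leq C/n$.

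It remains to compare $F_a$ with $\PP_n(v)$. Split the coordinates into two halves, and accordingly write $G_a-g_{a^*}=f_1+f_2$, where $\|f_j\|_2\leq C/\sqrt n$. Then
\[
F_a\,\Delta\,\PP_n(v)\subset\bigcup_{j=1,2}\big\{|g_{a^*}-t|\leq2|f_j|+|\tau-t|\big\}.
\]
Conditionally on the $j$-th half of the coordinates, $g_{a^*}$ has uniformly bounded density, as in \eqref{eq:envelope}. The $j$-th set therefore has measure at most $C(\|f_j\|_1+|\tau-t|)\leq C/\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By increasing $C_v$ we may assume that $n$ is large. By Lemma \ref{lem:monotone}, a minimizer becomes monotone after reflections of $\Q^n$. Proposition \ref{prop:rigid} applies to every sequence of minimizers, so for large $n$ all of them satisfy the hypothesis of Proposition \ref{prop:stab}. Lemma \ref{lem:select} concludes the proof, since relative perimeter in $\Q^n$ equals $\pi A$.
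\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
(1) Let $\delta$ be as in Lemma \ref{lem:select}. For large $n$, the set $F_{a^*}$ is admissible in the definition of $\I^\delta_n(v)$, and the infimum is attained by compactness. Symmetrizing successively in each coordinate produces a monotone set, and does not increase the perimeter \cite{Ros}. Nor does it increase the distance to the monotone set $\PP_n(v)$. So the infimum is attained by a monotone set, to which Lemma \ref{lem:select} applies with $a'=a^*$.

(2) Fix a small $\alpha>0$, and let $a$ be the unit vector with $a_1=\alpha$ and all other entries equal and positive. For large $n$ we have $\kappa\geq\alpha^4$ and $\omega\leq\alpha^2\kappa$. If $\alpha$ is small enough, then $\mu(F_a\,\Delta\,\PP_n(v))\leq\delta$, as in Step 1 above. Since $t^2<3$, Proposition \ref{prop:model} gives $A(F_a)\leq\varphi(t)-c\alpha^4$ for all large $n$.
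\end{proof}

\end{document}
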